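\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cF{\mathcal{F}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[A priori bounds for walks in changing networks]{A priori bounds for random walks in monotonically changing networks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary: 60J10; Secondary: 31C20, 39A14, 05C81}
\keywords{time-dependent conductances, recurrence, Rayleigh monotonicity, a priori bounds, Hardy's inequality}

\begin{abstract}
We prove a priori bounds for the Green function of a random walk whose conductances increase in time according to a schedule fixed in advance. On every locally finite graph its value at the starting point lies between half the final and twice the initial effective resistance to infinity. Together with a zero-one law this proves the conjecture of Amir, Benjamini, Gurel-Gurevich and Kozma for increasing conductances: the walk is recurrent if the final network is recurrent, and transient if the initial network is transient. We also obtain the sharp recurrence criterion for growing domains in $\Z^d$. The method is to test a difference equation with its own time-summed solution and to close the estimate with an inequality of Hardy type. Two natural extensions are shown to be false. Enlarging a growing graph of bounded degree can turn a transient walk into a recurrent one, contrary to a conjecture of Dembo, Huang and Sidoravicius. For decreasing conductances neither recurrence nor transience is inherited, even if each conductance changes at most once and by a bounded factor.
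\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to extend Rayleigh's monotonicity principle to networks which change while a random walk moves on them. The second is to find out where such an extension stops being true.

\medskip

Let $(V,E)$ be a connected, locally finite graph, with loops allowed, and let $o\in V$. Suppose that for each $t=0,1,2,\ldots$ we are given symmetric conductances $c_t(x,y)\geq0$ which vanish off $E$. We consider the Markov chain with $X_0=o$ and
\begin{equation}\label{walk}
\PP(X_{t+1}=y\mid X_t=x)=\frac{c_t(x,y)}{\pi_t(x)},\qquad \pi_t(x):=\sum_{y}c_t(x,y).
\end{equation}
It is called \emph{recurrent} if it almost surely visits $o$ infinitely often, and \emph{transient} if it almost surely does not. If the $c_t$ take only the values $0$ and $1$, then \eqref{walk} is simple random walk on a sequence of graphs. The quantity which we shall estimate is
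$$
G:=\sum_{t=0}^\infty\frac{\PP(X_t=o)}{\pi_t(o)}.
$$
When $c_t=c$ does not depend on $t$, it is classical that $G$ equals the effective resistance $R(c)$ from $o$ to infinity, cf.~\cite{LP}. Hence a network which lies below a recurrent one is recurrent, and a network which lies above a transient one is transient.

\medskip

Does this remain true if $c_t$ depends on $t$? Without some restriction it does not, since a travelling pattern of conductances can carry the walk along, see \cite{ABGK}, \cite{HK}. Amir, Benjamini, Gurel-Gurevich and Kozma \cite{ABGK} therefore considered conductances which are monotone in time. They proved recurrence and transience results on trees, both for increasing and for decreasing conductances. They also found a transient walk on $\Z^2$ whose conductances are raised from $1$ to $2$ in response to its path. They conjectured that a monotone environment cannot change the type of the walk in this way if it is chosen in advance.

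\medskip

For simple random walk on growing graphs of bounded degree, Dembo, Huang and Sidoravicius \cite{DHS} likewise conjectured that recurrence of the limit graph is inherited. They conjectured more generally that transience is preserved whenever one growing graph is replaced by a larger one. They also studied growing domains in $\Z^d$, $d\geq 3$, which lie between two balls of radius comparable to $r_t$. They proved transience if $\sum r_t^{-d}<\infty$ and, under additional hypotheses, recurrence if this sum diverges.

\medskip

Beyond trees, the results known to us need assumptions on the geometry or on the size of the changes. Dembo, Huang, Morris and Peres \cite{DHMP} proved transience of lazy walks with increasing conductances under isoperimetric inequalities of dimension greater than two. Huang \cite{Hu} treated growing finite graphs under isoperimetric assumptions. Dembo, Huang and Zheng \cite{DHZ} obtained Gaussian heat kernel bounds under uniform volume doubling and Poincar\'e inequalities, which covers lazy, uniformly elliptic walks on $\Z^d$. Park and Ray \cite{PR} allow any graph, but require the changes of the resistances to be summable over all edges and times.

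\medskip

We do not estimate the heat kernel. Instead we use an energy estimate that resembles the scheme by which McKenna, Reichel and Verbitsky \cite{MRV}, following Brezis and Turner \cite{BT}, obtained mesh-independent bounds for finite difference equations. There one tests the equation with the solution, and uses a Hardy inequality to bound the right-hand side by a power less than two of the Dirichlet norm. The resulting bound sees the network only through the constant in that inequality. Here we test the forward equation of \eqref{walk}. The test function is the solution summed over all later times. This last device goes back to Oleinik's uniqueness proof for the filtration equation, cf.~\cite[Chapter 5]{Va}.

\begin{theorem}[A priori bounds for increasing conductances]\label{main}
Let $c_0\leq c_1\leq\ldots$ and $\pi_0(o)>0$. Assume that $c_\infty:=\lim c_t$ is positive and finite on every edge. Then:
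\begin{itemize}
\item[(i)] $\frac12R(c_\infty)\leq G\leq 2R(c_0)$.
\item[(ii)] If $G<\infty$, then almost surely every vertex is visited finitely often. If $G=\infty$, then almost surely every vertex is visited infinitely often.
\end{itemize}
In particular, the walk is recurrent if $c_\infty$ is recurrent, and it is transient if $c_0$ is transient.
\end{theorem}

\begin{theorem}[A priori bounds for growing domains]\label{domains}
Let the assumptions of Theorem~\ref{main} hold.
\begin{itemize}
\item[(i)] With $|\pi_t|:=\sum_x\pi_t(x)$ one has $G\geq\sum_t|\pi_t|^{-1}$.
\item[(ii)] Let $V\subset\Z^d$, $d\geq3$, $o=0$, and let $2\leq r_0\leq r_1\leq\ldots$ be integers. If $c_t\geq1$ on all nearest-neighbour edges of the box $\{0,\ldots,r_t-1\}^d$, then
$$
G\leq 200+2^{d+2}\sum_t r_t^{-d}.
$$
\end{itemize}
In particular, simple random walk on growing subgraphs of $\Z^d$ which contain these boxes and have $O(r_t^d)$ vertices is recurrent if $\sum r_t^{-d}=\infty$, and transient otherwise.
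\end{theorem}

The next two theorems concern the second aim.

\begin{theorem}[No comparison between two growing graphs]\label{nocomp}
There are increasing sequences of finite connected graphs $H_t\subset H_t'$, with degrees at most $5$ and with the same union, such that simple random walk on $(H_t)$ is transient and simple random walk on $(H'_t)$ is recurrent.
\end{theorem}

\begin{theorem}[No comparison for decreasing conductances]\label{decr}
Each of the following occurs on a graph of bounded degree, for conductances $c_0\geq c_1\geq\ldots\geq c_\infty\geq c_0/20$ which change at most once on each edge:
\begin{itemize}
\item[(i)] $c_0$ and $c_\infty$ are recurrent, but the walk \eqref{walk} is transient;
\item[(ii)] $c_0$ and $c_\infty$ are transient, but the walk \eqref{walk} is recurrent.
\end{itemize}
\end{theorem}

\noindent
{\bf Remarks.} (a) Theorem~\ref{main} needs no laziness, no bound on the degrees and no bound on $c_\infty/c_0$. Theorem~\ref{domains} needs no regularity of the domains or of $r_t$. The bounds are explicit. For example, if $c_0\geq1$ on the edges of $\Z^d$, $d\geq3$, then the discrete Sobolev inequality of \cite{MRV} gives $R(c_0)\leq25$, so that $G\leq50$ however the conductances grow.

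(b) The factor $2$ in the upper bound cannot be replaced by $1$. On $\Z$ let $c_0(0,\pm1)=1$, and let the half-lines beyond $1$ and $-1$ have resistances $1$ and $\epsilon$. At time $1$ raise the conductance of $\{0,1\}$ to $1/\epsilon$. As $\epsilon\to0$ we have $R(c_0)\to\frac23$, whereas $G\to\frac12+\frac14$.

\medskip

In Section 2 we write \eqref{walk} as a difference equation. Section 3 collects the inequalities that we need and proves the energy identity on which the paper rests. Theorems~\ref{main} and \ref{domains} are proved in Section 4, Theorem~\ref{nocomp} in Section 5, and Theorem~\ref{decr} in Section 6. Some open questions follow. The proofs of two standard lemmas are given in the Appendix.

\medskip

Throughout, $\la\phi,\psi\ra:=\sum_x\phi(x)\psi(x)$, and $\delta_x$ is the indicator function of $x$. Measures on $V$ are identified with functions. For a bilinear form we write $\cE(\phi)$ in place of $\cE(\phi,\phi)$.

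\section{The network and the forward equation}

For conductances $c$ with $\pi(x)=\sum_yc(x,y)$ we set
$$
K\phi(x):=\sum_yc(x,y)\phi(y),\qquad \Delta\phi:=K\phi-\pi\phi,
$$
and we introduce the two non-negative forms
\begin{align*}
\cE(\phi,\psi)&:=\frac12\sum_{x,y}c(x,y)\big(\phi(x)-\phi(y)\big)\big(\psi(x)-\psi(y)\big),\\
\cM(\phi,\psi)&:=\frac12\sum_{x,y}c(x,y)\big(\phi(x)+\phi(y)\big)\big(\psi(x)+\psi(y)\big).
\end{align*}
If $\phi$ has finite support, then the symmetry of $c$ gives the summation rules
\begin{equation}\label{parts}
\cE(\phi,\psi)=\la\pi\phi-K\phi,\psi\ra,\qquad \cM(\phi,\psi)=\la\pi\phi+K\phi,\psi\ra.
\end{equation}
An index $t$ refers to $c_t$. We put $c_{-1}:=0$ and $\cD_t:=\cE_t-\cE_{t-1}$. Thus $\cD_t$ is the Dirichlet form of the conductances added at time $t$.

\begin{definition}
Let $w=(w_t)_{t\geq0}$ be a sequence of finitely supported functions on $V$, and let $w_{-1}:=0$. Its source is the sequence
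$$
\sigma^w_t:=\pi_tw_t-K_{t-1}w_{t-1},\qquad t\geq0.
$$
\end{definition}

If the conductances increase and $\pi_0(o)>0$, then $\pi_t(X_t)>0$ for all $t$, so the walk is well defined. In the following lemma we read $0/0$ as $0$.

\begin{lemma}[Forward equation]\label{forward}
Let the conductances increase and let $\pi_0(o)>0$.
\begin{itemize}
\item[(i)] Put $p_t(y):=\PP(X_t=y)$ and $u_t:=p_t/\pi_t$. Then $p_{t+1}=K_tu_t$. Hence $\sigma_0^u=\delta_o$ and $\sigma^u_t=0$ for $t\geq1$.
\item[(ii)] Start the walk at time $s$ at a vertex $x\neq o$ with $\pi_s(x)>0$, and let $\tau$ be the time of its first visit to $o$. Put $w_t:=0$ for $t<s$ and $w_t(y):=\PP_{s,x}(X_t=y,\,\tau>t)/\pi_t(y)$ for $t\geq s$. Then $\sigma_s^w=\delta_x$ and $\sigma^w_t=-\PP_{s,x}(\tau=t)\,\delta_o$ for $t\neq s$.
\end{itemize}
\end{lemma}

\begin{proof}
The supports are finite because the graph is locally finite. Part (i) is \eqref{walk}. In (ii) the Markov property gives $K_tw_t(y)=\PP_{s,x}(X_{t+1}=y,\,\tau>t)$ for $t\geq s$, and the claim follows.
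\end{proof}

\section{Discrete inequalities and the energy identity}

By Dirichlet's principle, cf.~\cite[Chapter 2]{LP}, the resistance $R(c)$ is the best constant in the Hardy inequality with weight $\delta_o$,
\begin{equation}\label{hardy}
\phi(o)^2\leq R(c)\,\cE(\phi)\quad\mbox{for all finitely supported }\phi.
\end{equation}
Here $R(c)=\infty$ if no such inequality holds, and this happens exactly when $c$ is recurrent.

A \emph{flow} from a measure $\nu$ to a measure $\nu'$ is a finitely supported antisymmetric function $\eta$ on the edges with $\sum_y\eta(x,y)=\nu(x)-\nu'(x)$. Its \emph{energy} is $\sum_e\eta(e)^2/c(e)$, summed over unoriented edges. If this energy is $r$, then summation by parts and the Cauchy-Schwarz inequality give
\begin{equation}\label{flow}
\la\nu-\nu',\phi\ra^2\leq r\,\cE(\phi).
\end{equation}
In particular, $(\phi(x)-\phi(y))^2\leq r\cE(\phi)$ if $x$ and $y$ are joined by a path of resistance $r$.

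\begin{lemma}[Poincar\'e's inequality]\label{poincare}
Let $m_n$ be the uniform probability measure on $\{0,\ldots,2^n-1\}^d$. If $c\geq1$ on the nearest-neighbour edges of $\{0,\ldots,2^{n+1}-1\}^d$, then
$$
\la m_n-m_{n+1},\phi\ra^2\leq2^{-n(d-2)}\cE(\phi).
$$
\end{lemma}

Now fix an integer $T\geq1$. For a sequence $w$ we denote by the corresponding capital letter its sums over later times,
$$
W_t:=\sum_{j=t}^{T-1}w_j\quad(0\leq t<T),\qquad W_T:=0.
$$
For two sequences $u,w$ we define
$$
Q(u,w):=\sum_{t=0}^{T-1}\Big(\cD_t(U_t,W_t)+\cM_t(u_t,w_t)\Big).
$$
If the conductances increase, then every form in this sum is non-negative.

\begin{theorem}[Energy identity]\label{energy}
For any two sequences $u,w$ of finitely supported functions,
$$
Q(u,w)=\sum_{t=0}^{T-1}\Big(\la\sigma_t^u,W_t\ra+\la\sigma_t^w,U_t\ra\Big).
$$
\end{theorem}

\begin{proof}
Both sides are symmetric and bilinear, so we may take $w=u$. From $u_t=U_t-U_{t+1}$ and \eqref{parts} we get
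\begin{align*}
\cE_t(U_t)-\cE_t(U_{t+1})+\cM_t(u_t)
&=\la\pi_tu_t-K_tu_t,U_t+U_{t+1}\ra\\
&\qquad+\la\pi_tu_t+K_tu_t,U_t-U_{t+1}\ra\\
&=2\la\pi_tu_t,U_t\ra-2\la K_tu_t,U_{t+1}\ra.
\end{align*}
We sum over $0\leq t<T$ and shift the index in the terms with $U_{t+1}$. Since $U_T=0$ and $c_{-1}=0$, the left-hand side becomes $Q(u)$ and the right-hand side becomes $2\sum_t\la\sigma^u_t,U_t\ra$.
\end{proof}

\section{Increasing conductances}

In this section the assumptions of Theorem~\ref{main} hold, and $p_t$, $u_t$ are as in Lemma~\ref{forward}(i). We write $G_s:=\sum_{t<s}u_t(o)$. Then $U_s(o)=G_T-G_s$, and $0<G_T\uparrow G$ as $T\to\infty$. Since $u_t\geq0$, the rule \eqref{parts} gives
\begin{equation}\label{mass}
\cM_t(u_t)\geq\sum_x\pi_t(x)u_t(x)^2.
\end{equation}

\begin{lemma}[Bounds for the Dirichlet norms]\label{basic}
For every $T\geq1$ the following hold:
\begin{itemize}
\item[(i)] $Q(u)=2G_T$;
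\item[(ii)] $\la\delta_o-p_T,\phi\ra^2\leq2G_T\,\cE_T(\phi)$ for all finitely supported $\phi$;
\item[(iii)] $\cE_s(U_s)\leq8G_T$ for $0\leq s<T$.
\end{itemize}
\end{lemma}

\begin{proof}
(i): This follows from Theorem~\ref{energy} and Lemma~\ref{forward}(i).

(ii): By \eqref{parts} we have $\la p_t-p_{t+1},\phi\ra=\cE_t(u_t,\phi)=\sum_{j\leq t}\cD_j(u_t,\phi)$. Summation over $t<T$ yields
$$
\la\delta_o-p_T,\phi\ra=\sum_{j<T}\cD_j(U_j,\phi).
$$
Now use the Cauchy-Schwarz inequality, part (i) and $\sum_{j<T}\cD_j\leq\cE_T$.

(iii): Let $w_t:=0$ for $t<s$ and $w_t:=u_t$ for $t\geq s$. The source of $w$ equals $p_s$ at time $s$ and vanishes at all other times. Moreover $W_t=U_s$ for $t\leq s$. Theorem~\ref{energy} therefore gives
$$
\cE_s(U_s)=\sum_{t\leq s}\cD_t(W_t)\leq Q(w)=2\la p_s,U_s\ra.
$$
We apply (ii) with $s$ in place of $T$, which is trivial if $s=0$, to $\phi=U_s$. This leads to
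$$
\cE_s(U_s)\leq2(G_T-G_s)+2\sqrt{2G_s\cE_s(U_s)}\leq2G_T+2G_s+\tfrac12\cE_s(U_s),
$$
and the claim follows from $G_s\leq G_T$.
\end{proof}

\noindent
\emph{Proof of Theorem~\ref{main}:} (i): If $R(c_0)<\infty$, then Hardy's inequality \eqref{hardy} and Lemma~\ref{basic}(i) give
$$
G_T^2=U_0(o)^2\leq R(c_0)\,\cE_0(U_0)\leq2R(c_0)\,G_T.
$$
This is the upper bound. For the lower bound we may assume $G<\infty$. By \eqref{mass} and Lemma~\ref{basic}(i) we have $\sum_tp_t(x)^2\leq2G\pi_\infty(x)$, so $p_t(x)\to0$ for every $x$. Letting $T\to\infty$ in Lemma~\ref{basic}(ii) we obtain $\phi(o)^2\leq2G\,\cE_\infty(\phi)$ for all finitely supported $\phi$. Hence $R(c_\infty)\leq2G$.

\medskip

(ii): If $x$ is joined to $o$ by a path of resistance $r$ in the network $c_s$, then \eqref{flow} and Lemma~\ref{basic}(iii) show that
\begin{equation}\label{osc}
|U_s(x)-U_s(o)|\leq\sqrt{8rG_T}\quad\mbox{for all }T>s.
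\end{equation}
Every $x$ has such a path when $s$ is large. If $G<\infty$, it follows that $\sum_{t\geq s}p_t(x)\leq\pi_\infty(x)(G+\sqrt{8rG})<\infty$. So $x$ is almost surely visited finitely often.

Now let $G=\infty$. Fix $s$ and $x\neq o$ with $p_s(x)>0$. Then $x$ is joined to $o$ in $c_s$ by a path, of resistance $r$ say. Let $\tau$ and $w$ be as in Lemma~\ref{forward}(ii), let $T>s$, and put $\alpha:=\PP_{s,x}(\tau=\infty)$. Since $W_t(o)=0$ for all $t$, Theorem~\ref{energy} gives $Q(w)=2W_s(x)$. Since $W_t=W_s$ for $t\leq s$, we also have
$$
W_s(x)^2\leq r\,\cE_s(W_s)\leq r\,Q(w)=2r\,W_s(x).
$$
Thus $Q(w)\leq4r$ for every $T$. Next we apply Theorem~\ref{energy} to the pair $u,w$. As $U_t(o)$ is non-increasing in $t$,
$$
Q(u,w)=U_s(x)-\sum_{s<t<T}\PP_{s,x}(\tau=t)\,U_t(o)\geq U_s(x)-(1-\alpha)U_s(o).
$$
On the other hand $Q(u,w)\leq\sqrt{Q(u)Q(w)}\leq\sqrt{8rG_T}$. With \eqref{osc} we arrive at
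$$
\alpha\,(G_T-G_s)\leq2\sqrt{8rG_T}.
$$
Since $G_T\to\infty$, this forces $\alpha=0$. So for every $s$ the walk almost surely visits $o$ at some time $t\geq s$. Finally, for each edge $\{x,y\}$ the probability \eqref{walk} tends to a positive limit. By the conditional Borel-Cantelli lemma, the neighbours of a vertex which is visited infinitely often are almost surely visited infinitely often. As the graph is connected, the proof is complete. \qed

\medskip

The upper bound in Theorem~\ref{main} says nothing if $c_0$ is a finite network. The next result covers this case by replacing \eqref{hardy} with averages against a moving test measure.

\begin{theorem}[A priori bounds from test measures]\label{test}
Let $\mu_{-1}=\delta_o$, and for $t\geq0$ let $\mu_t$ be a finitely supported probability measure on $\{\pi_t>0\}$. Put $\gamma_t:=\sum_x\mu_t(x)^2/\pi_t(x)$. Suppose that $\alpha_t,\beta_t\geq0$ satisfy
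$$
|\la\mu_{t-1}-\mu_t,\phi\ra|\leq\sqrt{\alpha_t\cD_t(\phi)}+\beta_t\sqrt{\cE_t(\phi)}
$$
for all $t\geq0$ and all finitely supported $\phi$. Then
$$
G\leq4\sum_t(\alpha_t+\gamma_t)+16\Big(\sum_t\beta_t\Big)^2.
$$
\end{theorem}

\begin{proof}
Summing $\la\mu_{t-1},U_t\ra-\la\mu_t,U_{t+1}\ra$ over $t<T$ we find
$$
G_T=\sum_{t<T}\Big(\la\mu_{t-1}-\mu_t,U_t\ra+\la\mu_t,u_t\ra\Big).
$$
By \eqref{mass} we have $\la\mu_t,u_t\ra\leq\sqrt{\gamma_t\cM_t(u_t)}$. The Cauchy-Schwarz inequality and Lemma~\ref{basic}(i), (iii) now give
$$
G_T\leq\Big(\sum_t(\alpha_t+\gamma_t)\Big)^{1/2}\sqrt{2G_T}+\Big(\sum_t\beta_t\Big)\sqrt{8G_T}.
$$
Divide by $\sqrt{G_T}$, take squares and let $T\to\infty$.
\end{proof}

\noindent
\emph{Proof of Theorem~\ref{domains}:} (i): If $|\pi_t|<\infty$, then $\cM_t(u_t,1)=2$ and $\cM_t(1)=2|\pi_t|$. Hence $\cM_t(u_t)\geq2/|\pi_t|$, and Lemma~\ref{basic}(i) gives the claim.

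(ii): Let $n(t):=\lfloor\log_2r_t\rfloor$ and $\mu_t:=m_{n(t)}$, with $m_n$ as in Lemma~\ref{poincare}. Note that $m_0=\delta_o$ and put $n(-1):=0$. In Theorem~\ref{test} we can take $\alpha_t=0$ and
$$
\beta_t=\sum_{n(t-1)\leq n<n(t)}2^{-n(d-2)/2}.
$$
Then $\sum_t\beta_t\leq\sum_{n\geq0}2^{-n/2}<7/2$. Since $\pi_t\geq1$ on the box, we have $\gamma_t\leq2^{-dn(t)}\leq2^dr_t^{-d}$. This proves the bound. The last assertion of the theorem follows from (i), (ii) and Theorem~\ref{main}(ii), applied to the component of $o$ in the limit graph. \qed

\section{Comparison of two growing graphs}

By attaching very large trees to the vertices of a set $S$ one can make the walk stop at $S$ for a long time. In this way a growing graph can force the walk to visit prescribed sets one after the other. We first study this procedure on a fixed network.

Consider a finite network, a probability measure $\nu$, and a set $S$ which meets every component. Let $g$ be the solution of
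\begin{equation}\label{poisson}
-\Delta g=\nu\ \mbox{ off }S,\qquad g=0\ \mbox{ on }S.
\end{equation}
For the walk with initial law $\nu$, the value $g(x)$ is the expected number of visits to $x$ before $S$ is hit, divided by $\pi(x)$. We call $g$ the \emph{local time}. The hitting distribution on $S$ is $\nu+\Delta g$.

\begin{lemma}[Network reduction]\label{reduction}\
\begin{itemize}
\item[(i)] The function $g$ depends continuously on $\nu$ and on the conductances, as long as $S$ meets every component.
\item[(ii)] Let a connected part of the network meet the rest in one or two vertices, and let its other vertices lie neither in $S$ nor in the support of $\nu$. In the first case $g$ is constant on this part, and the part can be deleted. In the second case it can be replaced by one edge of the same effective resistance. Neither operation changes $g$ or $\nu+\Delta g$ on the rest.
\end{itemize}
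\end{lemma}

Given \emph{targets} $S_1,\ldots,S_s$, we run the walk until it hits $S_1$, from there until it hits $S_2$, and so on. The sum $\ell$ of the $s$ local times satisfies
\begin{equation}\label{balance}
\Delta\ell=(\mbox{final distribution})-(\mbox{initial distribution}).
\end{equation}

\begin{definition}
A block $\Gamma$ is a finite connected simple graph with unit conductances, with degrees at most $4$ and with two terminals $x^-\neq x^+$ of degree one, together with the following data:
\begin{itemize}
\item[(i)] probability measures $\delta_{x^-}=\nu_0,\nu_1,\ldots,\nu_s=\delta_{x^+}$ with supports $S_0,\ldots,S_s$, where $x^-\notin S_l$ for $l\geq1$;
\item[(ii)] a partition of the edges into sets $E_1,\ldots,E_s$, where every edge of $E_l$ has an endpoint in $S_{l-1}$;
\item[(iii)] for each step $l=1,\ldots,s$ a flow from $\nu_{l-1}$ to $\nu_l$ supported on $E_l$, such that the energies of these flows add up to the effective resistance $\rho$ between $x^-$ and $x^+$.
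\end{itemize}
We put $\lambda(\Gamma):=\ell(x^-)/\rho$, where $\ell$ is the total local time of the walk from $x^-$ with targets $S_1,\ldots,S_s$.
\end{definition}

The $\nu_l$ need not be the hitting distributions of this walk. A single edge is a block with $\lambda=1$. By \eqref{balance} we always have $\ell(x^-)-\ell(x^+)=\rho$, so that $\lambda\geq1$.

\begin{lemma}[Slow blocks]\label{blocks}
There are blocks for which $\lambda$ is arbitrarily large.
\end{lemma}

The graphs used below are variants of Laakso's graphs \cite{La}. The targets were suggested by Garnett's Cantor set \cite{Ga}, whose Cauchy transform picks up a contribution from every scale.

\begin{proof}
Let $\Gamma$ be a block with resistance $\rho$ and $\lambda=\lambda(\Gamma)$. For every $\epsilon_0>0$ we construct a block $\Gamma'$ with
\begin{equation}\label{gain}
\lambda(\Gamma')\geq\lambda+\frac1{16\lambda-8}-\epsilon_0.
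\end{equation}
This shows that the supremum of $\lambda$ over all blocks cannot be finite.

\medskip

\emph{Step 1: a diamond.} Put $M\geq2$ copies of $\Gamma$ in series, and put two such chains in parallel. The resulting diamond has resistance $\rho_1=M\rho/2$. Start the walk at its left end, and use in succession the targets of the $M$ copies in one of the two chains. Let $a$ and $b$ be the total local times at the left and right end. By \eqref{balance} we have $a-b=\rho_1$, so $a>0$.

While the $i$-th copy is in use, the rest of the diamond acts as an edge of resistance $(2M-1)\rho$ between its terminals. So the local times $a_M$, $b_M$ at these terminals during this period do not depend on $i$. By Lemma~\ref{reduction}(i) they tend to $\lambda\rho$ and $(\lambda-1)\rho$ as $M\to\infty$. At the other junctions the local time is obtained by linear interpolation around the cycle. With $\xi=(a_M-b_M)/(2M-1)$, its values at the two ends of the diamond are $a_M-(i-1)\xi$ and $b_M+(M-i)\xi$. Summation over $i$ gives $a+b=M(a_M+b_M)$. Hence $(a+b)/\rho_1\to4\lambda-2$, and
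\begin{equation}\label{limit}
\frac{a^2}{(a+b)\rho_1}\to\frac{(4\lambda-1)^2}{4(4\lambda-2)}=\lambda+\frac1{16\lambda-8}\quad\mbox{as }M\to\infty.
\end{equation}

\medskip

\emph{Step 2: the new block.} Let $N>D\geq2$. Put $N$ diamonds in series, with junctions $x_0,\ldots,x_N$, and attach new terminals to $x_0$ and $x_N$ by single edges. The degrees are at most $4$, and the resistance is $N\rho_1+2$.

The first step moves the unit mass from the left terminal to $x_0$. There it is split into a front half and a rear half. Then follow $N+D$ rounds. In round $i$ the front half passes through the lower chain of diamond $i$ if $i\leq N$, and rests at $x_N$ otherwise. At the same time the rear half passes through the upper chain of diamond $i-D$ if $i>D$, and rests at $x_0$ otherwise. Each passage uses the measures, edge sets and flows of the $M$ copies of $\Gamma$, with measures and flows multiplied by $\frac12$. The last step moves the mass from $x_N$ to the right terminal. Every edge is used in exactly one step, and the total energy is $2+2N\cdot M\rho/4=2+N\rho_1$. So we have defined a block $\Gamma'$.

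\medskip

\emph{Step 3: its local time.} Consider the walk in a round $i$ with $D<i\leq N$. It starts at the left end of one of the two active diamonds and finishes at the right end of one of them. By Lemma~\ref{reduction}(ii) we may keep only these two diamonds, joined by an edge of conductance $\epsilon=1/((D-1)\rho_1)$. The local time at the left terminal of $\Gamma'$ equals that at the left end of the rear diamond. The reduced network does not depend on $i$. So from round to round the walk performs a homogeneous Markov chain on the two states ``rear'' and ``front''. Let $q$ be the probability of passing from rear to front, and $q'$ that of passing from front to rear.

Each target meets both diamonds, so Lemma~\ref{reduction}(i) applies down to $\epsilon=0$. Thus, as $\epsilon\to0$, the local times at the ends of the starting diamond tend to $a$ and $b$, and those in the other diamond tend to $0$. By \eqref{balance}, the probability of finishing in the other diamond is $\epsilon$ times the difference of the local times across the joining edge. Hence $q/\epsilon\to b$ and $q'/\epsilon\to a$.

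For fixed large $D$, the expected fraction of rounds which start in the rear tends to $q'/(q+q')$ as $N\to\infty$. Each such round contributes a local time $a+o(1)$ at the left terminal, where $o(1)$ refers to $D\to\infty$. All other contributions are non-negative. Therefore
$$
\liminf_{D\to\infty}\,\liminf_{N\to\infty}\lambda(\Gamma')\geq\frac{a}{a+b}\cdot\frac a{\rho_1}.
$$
Together with \eqref{limit} this proves \eqref{gain}.
\end{proof}

\noindent
\emph{Proof of Theorem~\ref{nocomp}:} For $k\geq1$ choose a block $\Gamma_k$ with $\lambda(\Gamma_k)\geq4^k$. Let $\rho_k$ be its resistance and $s_k$ its number of steps. Put $n_0:=0$ and choose integers $n_k\geq n_{k-1}+2$ so large that
$$
s_k2^{-n_k/2}\leq2^{-k},\qquad J_k:=\lceil2^{n_k}4^{-k}/\rho_k\rceil\geq18s_k.
$$
Then
\begin{equation}\label{scale}
4^{-k}\leq J_k2^{-n_k}\rho_k\leq2\cdot4^{-k}.
\end{equation}

\medskip

\emph{Step 1: two growing networks.} Take the half-line $o=0,1,2,\ldots$ with conductance $2^n$ on the edge $\{n-1,n\}$. For each $k$ replace the edge $\{n_k-1,n_k\}$ by $\Gamma_k$, and subdivide every edge of $\Gamma_k$ into $J_k$ edges of conductance $2^{n_k}$. To every vertex $z$ in a target of $\Gamma_k$ attach a ray $z=z^0,z^1,z^2,\ldots$, with conductance $2^{n_k+j}$ on $\{z^j,z^{j+1}\}$. Its resistance is $2^{1-n_k}$.

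We number the steps of $\Gamma_1,\Gamma_2,\ldots$ consecutively by $l=1,2,\ldots$, and write $\nu_l$, $S_l$, $E_l$ accordingly. Times $0=t_0<t_1<\ldots$ will be chosen in Step 3. Suppose that step $l$ belongs to $\Gamma_k$ and that $t_{l-1}\leq t<t_l$. Then $c_t'$ consists of
\begin{itemize}
\item the line with its subdivided blocks, up to and including $\Gamma_k$;
\item the first $t_j$ edges of the ray at $z$, for all $j\leq l$ and $z\in S_j$.
\end{itemize}
All other edges have conductance zero. The network $c_t$ is the same, except that of the subdivided edges of $\Gamma_k$ it contains only those coming from the sets $E_j$ with $j\leq l$. Both sequences are increasing, consist of finite connected networks, and have the same limit.

These networks are quotients of unweighted graphs. Take the binary tree with root $o$, and replace each of the $2^{n_k}$ edges between the levels $n_k-1$ and $n_k$ by the subdivided block $\Gamma_k$. Join each copy of a target vertex by one edge to the root of a new binary tree. This graph has degrees at most $5$. It projects onto our network, and each conductance is the number of preimages of its edge. Let $H_t$ and $H'_t$ be the preimages of $c_t$ and $c'_t$. By symmetry, the simple random walks on $(H_t)$ and $(H'_t)$ project to the walks \eqref{walk} for $(c_t)$ and $(c'_t)$. The root is the only preimage of $o$. So it suffices to consider the two weighted walks.

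\medskip

\emph{Step 2: the smaller network is transient.} This holds for every choice of the $t_l$. For $t_{l-1}\leq t<t_l$ put
$$
\mu_t:=\mu^{(l)}:=\sum_{z\in S_l}\nu_l(z)\,\delta_{z^{t_l}}.
$$
We apply Theorem~\ref{test}. First, $\sum_t\gamma_t\leq\sum_lt_l2^{1-t_l}<\infty$. The test measure changes only at the times $t_{l-1}$. We split this change into the moves from $\mu^{(l-1)}$ to $\nu_{l-1}$, from $\nu_{l-1}$ to $\nu_l$, and from $\nu_l$ to $\mu^{(l)}$, where $\mu^{(0)}=\nu_0=\delta_o$.

By \eqref{flow}, each of the $2s_k$ moves along the rays of $\Gamma_k$ contributes at most $2^{(1-n_k)/2}$ to $\sum\beta_t$. In the first step of $\Gamma_k$ the mass has to be carried along the line from $n_{k-1}$ to $n_k-1$, which contributes at most $2^{-n_{k-1}/2}$. Hence $\sum\beta_t<\infty$. The remaining moves are made by the flows of the blocks. The flow of step $l$ uses only edges which are added to $c_t$ at the time $t_{l-1}$. So \eqref{flow} applies to the form $\cD_{t_{l-1}}$, and by \eqref{scale}
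$$
\sum_t\alpha_t=\sum_kJ_k2^{-n_k}\rho_k<\infty.
$$
Thus $G<\infty$, and the walk is transient.

\medskip

\emph{Step 3: the larger network is recurrent.} We call the ray at $z$, including $z$, the pocket of $z$. Let step $l$ belong to $\Gamma_k$. If it is the first step of $\Gamma_k$, we now let $S_{l-1}$ denote the set consisting of the left terminal of $\Gamma_k$, and take as its pocket this terminal together with everything to its left. In that case the walk is certainly in this pocket at time $t_{l-1}$.

For $z\in S_{l-1}$ let $P_l(z,\cdot)$ be the hitting distribution on $S_l$ of the walk on the block $\Gamma_k$ started at $z$. Let $g_l(z)$ be its local time at the left terminal.

Suppose that $t_1,\ldots,t_{l-1}$ have been chosen. Let $\mathcal N_l$ be the network $c'_{t_{l-1}}$ with the rays at $S_l$ made infinite. It does not depend on $t_l$. Since $X_t$ is within distance $t$ of $o$, between the times $t_{l-1}$ and $t_l$ the walk moves exactly as on the fixed transient network $\mathcal N_l$.

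Start the walk on $\mathcal N_l$ in the pocket of $z\in S_{l-1}$. If $z\notin S_l$, this pocket is finite and the walk passes through $z$. By Lemma~\ref{reduction}(ii), the first pocket of $S_l$ which it meets is that of $z'$ with probability $P_l(z,z')$, and its local time at $o$ up to then is at least $J_k2^{-n_k}g_l(z)$. Both statements hold trivially if $z\in S_l$. In units of $2^{n_k}$, the conductance from $z'$ to infinity along its ray is $\frac12$, and the conductance from $z'$ to the other vertices of the unsubdivided block is at most $4/J_k$. So once the walk is in the pocket of $z'$, with probability at least $1-8/J_k$ it eventually stays there.

Only finitely many positions are possible at time $t_{l-1}$. We can therefore choose $t_l$ so large that, from each possible position in the pocket of any $z\in S_{l-1}$,
\begin{itemize}
\item $X_{t_l}$ lies in the pocket of $z'\in S_l$ with probability at least $(1-9/J_k)P_l(z,z')$;
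\item the local time at $o$ during $[t_{l-1},t_l)$ is at least $\frac12J_k2^{-n_k}g_l(z)$.
\end{itemize}
We have $(1-9/J_k)^{s_k}\geq\frac12$. By the Markov property and \eqref{scale}, the steps of $\Gamma_k$ together contribute at least
$$
\tfrac14J_k2^{-n_k}\rho_k\,\lambda(\Gamma_k)\geq\tfrac14
$$
to $G$. Hence $G=\infty$, and the walk is recurrent by Theorem~\ref{main}(ii). \qed

\section{Decreasing conductances}

For decreasing conductances the form $Q$ has no sign. As in the examples of \cite{ABGK} and \cite{HK}, we let the walk ride on a moving front. Here the front passes each edge only once, and it pushes the walk sideways against a drift.

Consider the points $(k,h)\in\Z^2$ with $k\geq0$ and $k+h$ even. We call $k$ the column and $h$ the height. For times $0=t_0<t_1<\ldots$ we define
\begin{align*}
c_t\big((k,h),(k+1,h-1)\big)&:=2\cdot2^{-h},\\
c_t\big((k,h),(k+1,h+1)\big)&:=\begin{cases}5\cdot2^{-h}&\mbox{if }t<t_{k+1},\\ \frac14\cdot2^{-h}&\mbox{if }t\geq t_{k+1}.\end{cases}
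\end{align*}
From this lattice we build two networks, each with a distinguished set $B$.

\medskip

\emph{Network I} is the part $\{h\geq0\}$, with $o=(0,0)$ and $B=\{h\geq1\}$.

\medskip

\emph{Network II} is the part $\{h<\sqrt k+2\}$, together with a path $y_0,y_1,\ldots$ of new vertices with unit conductances. We count $y_k$ as a member of column $k$. We join it to the unique point $z_k=(k,h)$ with $\sqrt k\leq h<\sqrt k+2$, by an edge of conductance $2^{-h}$. Here $o=y_0$ and $B=\{(k,h):h<\sqrt k\}$.

\medskip

In both networks we add at each vertex $x$ of column $k$ a loop whose conductance is constant in time. It is $L_k$ times the sum of the other conductances at $x$ at time $0$, where $L_k\geq1$. Note that all lattice neighbours of a point of $B$ belong to the network.

We say that the walk \emph{moves} at time $t$ if $X_{t+1}\neq X_t$. Such a move is called \emph{regular} if $t_m\leq t<t_{m+1}$, where $m$ is the largest column visited up to time $t$.

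\begin{lemma}[Synchronization]\label{sync}
The numbers $t_k$ and $L_k$ can be chosen so that almost surely the walk reaches every column and all but finitely many moves are regular.
\end{lemma}

\begin{proof}
At any time, the probability of a move from a vertex of column $k$ lies between $1/(20L_k+1)$ and $1/L_k$. At a point of height $h$ the conductances other than the loop add up to at most $19\cdot2^{-h}$. It follows that in both networks a move increases the column with probability at least $1/76$.

Let $\tau_k$ be the hitting time of column $k$. From any vertex in the columns $0,\ldots,k$, and at any time, column $k+1$ is reached within $k+1$ steps with probability at least $\prod_{i\leq k}(76(20L_i+1))^{-1}$. Put $L_0:=1$. Given $L_0,\ldots,L_k$ and $t_k$, we can therefore choose $t_{k+1}>t_k$ such that $\PP(\tau_{k+1}>t_{k+1})\leq2^{-k}$, whatever the later choices are. Then we put $L_{k+1}:=2^kt_{k+1}$. The probability of a move from column $k+1$ before time $t_{k+1}$ is at most $2^{-k}$.

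By the Borel-Cantelli lemma, almost surely for all large $k$ we have $\tau_k\leq t_k$, and there is no move from column $k$ before time $t_k$. Consider a move at a time $t\in[t_k,t_{k+1})$ with $k$ large. Column $k$ has been reached by time $t$. If column $k+1$ had been reached as well, there would be a move from it at a time at most $t$, which is excluded. So the move is regular.
\end{proof}

Fix such a choice. Let $\cF_n$ be generated by the time of the $n$-th move and the path up to that time. Given $\cF_n$, the $n$-th move is chosen in proportion to the current conductances of the edges other than the loop. If it starts at a lattice point $(k,h)$, and $m$ is the largest column visited so far, we put
$$
Y_n:=h-2(m-k).
$$

\begin{lemma}[Upward drift]\label{drift}
If the $n$-th move is regular and starts in $B$, then $|Y_{n+1}-Y_n|\leq3$ and $\EE(Y_{n+1}-Y_n\mid\cF_n)\geq\frac1{17}$.
\end{lemma}

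\begin{proof}
The conductances, in units of $2^{-h}$, and the increments of $Y$ are as follows:
$$
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{k=m}&\multicolumn{2}{c}{k<m}\\
\mbox{move to}&\mbox{conductance}&\mbox{increment}&\mbox{conductance}&\mbox{increment}\\ \hline
(k+1,h+1)&5&1&1/4&3\\
(k+1,h-1)&2&-1&2&1\\
(k-1,h+1)&1&-1&1&-1\\
(k-1,h-1)&1/2&-3&1/2&-3
\end{array}
$$
The mean increments are $\frac1{17}$ and $\frac1{15}$. If $k=0$, the last two rows are absent, and the means are larger.
\end{proof}

\noindent
\emph{Proof of Theorem~\ref{decr}:} (i): We use Network I. The total conductance between two consecutive columns is bounded independently of the column. So $c_0$ and $c_\infty$ are recurrent by the Nash-Williams criterion \cite[Chapter 2]{LP}, applied to the disjoint cutsets of edges leaving the squares $\{k,h\leq n\}$. Indeed, the edges leaving through the top of such a square have total conductance $O(n2^{-n})$.

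Put $Z_n:=\min\{1,e^{-Y_n/153}\}$. We claim that $\EE(Z_{n+1}\mid\cF_n)\leq Z_n$ if the $n$-th move is regular. This is trivial if $Y_n\leq0$. If $Y_n\geq1$, the move starts in $B$, and the claim follows from Lemma~\ref{drift} and the inequality $e^{-x}\leq1-x+x^2$ for $|x|\leq1$.

Thus for each $n_0$ the sequence $(Z_n)_{n\geq n_0}$, stopped at the first irregular move, is a bounded supermartingale. By Lemma~\ref{sync}, $Z_n$ converges almost surely. The increments of $Y_n$ are odd integers. Hence either $Y_n\to\infty$, or $Y_n\leq0$ for all large $n$. The second alternative is impossible, because $Y_n=h\geq1$ whenever the walk has just entered an odd column for the first time. So the height tends to infinity, and the walk is transient.

\medskip

(ii): We use Network II. The path $(k,-k)$, $k\geq0$, has finite resistance, so $c_0$ and $c_\infty$ are transient.

On the event that the walk stays in $B$ from some time on, Lemmas~\ref{sync} and \ref{drift} and the strong law for bounded martingale differences give $\liminf Y_n/n\geq\frac1{17}$ almost surely. But in $B$ we have $Y_n\leq h<\sqrt k\leq\sqrt n$. So almost surely the walk is outside $B$ at arbitrarily late times. At such a time it is at some $z_k$ or $y_k$.

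From $z_k$ the next move leads to $y_k$ with probability at least $1/19$. Let $\epsilon_i\leq2^{-\sqrt i}$ be the conductance of $\{y_i,z_i\}$. Let $N_i$ be the number of visits to $i$ which simple random walk on $\Z$, started at $k$, makes before it hits $0$. Then $\EE N_i\leq2i$. By Jensen's inequality, the probability that our walk goes from $y_k$ to $y_0$ without leaving the path is
$$
\EE\prod_{i\geq1}\Big(1+\frac{\epsilon_i}2\Big)^{-N_i}\geq\exp\Big(-\sum_{i\geq1}i\,2^{-\sqrt i}\Big)>0.
$$
So whenever the walk is outside $B$, the conditional probability of a visit to $o$ at that time or later is bounded below by a positive constant. By L\'evy's zero-one law, $o$ is almost surely visited infinitely often. \qed

\section{Open problems and extensions}

The following questions are left open by our results.
\begin{itemize}
\item[(i)] What are the best constants in Theorem~\ref{main}(i)? By Remark (b) the constant in the upper bound lies between $9/8$ and $2$.
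\item[(ii)] Can the graphs in Theorem~\ref{nocomp} be chosen as subgraphs of $\Z^d$? Theorem~\ref{domains} shows that the smaller ones could not contain boxes with $\sum r_t^{-d}<\infty$.
\item[(iii)] Is the walk on $\Z^2$ recurrent if the conductances decrease and stay between two positive constants? The examples of Section 6 use conductances which are unbounded in space.
\item[(iv)] Can the factor $20$ in Theorem~\ref{decr} be replaced by every number greater than $1$?
\end{itemize}

\section*{Appendix}

\noindent
\emph{Proof of Lemma~\ref{poincare}:} Let $N=2^{n+1}$. The graph Laplacian of the path $\{0,\ldots,N-1\}$ has the eigenfunctions $\cos(\pi j(x+\frac12)/N)$ with eigenvalues $4\sin^2(\pi j/2N)$, $0\leq j<N$. Their tensor products form an eigenbasis on the box $\Lambda=\{0,\ldots,N-1\}^d$. So the smallest positive eigenvalue on $\Lambda$ is $4\sin^2(\pi/2N)\geq4/N^2$. With $\bar\phi:=\la m_{n+1},\phi\ra$ we obtain
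$$
\la m_n,\phi-\bar\phi\ra^2\leq2^{-nd}\sum_{x\in\Lambda}(\phi(x)-\bar\phi)^2\leq2^{-nd}\,\frac{N^2}4\,\cE(\phi).
$$
\qed

\medskip

\noindent
\emph{Proof of Lemma~\ref{reduction}:} (i): If $S$ meets every component, then $\cE$ is positive definite on the functions which vanish on $S$. So \eqref{poisson} is an invertible linear system whose coefficients depend continuously on the data.

(ii): The function $g$ is harmonic at all vertices of the part other than the points of attachment. If there is one such point, $g$ is constant on the part by the maximum principle, and the part does not contribute to $\Delta g$. If there are two, say $x$ and $y$, then the current through the part is $g(x)-g(y)$ divided by its effective resistance. So it contributes to $\Delta g(x)$ and $\Delta g(y)$ exactly as a single edge of this resistance does. The claim follows from the uniqueness of the solution of \eqref{poisson}. \qed

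\begin{thebibliography}{99}
\bibitem{ABGK} G. Amir, I. Benjamini, O. Gurel-Gurevich and G. Kozma, {\sl Random walk in changing environment.} Stochastic Process. Appl. {\bf 130} (2020), 7463--7482.
\bibitem{BT} H. Brezis and R.E.L. Turner, {\sl On a class of superlinear elliptic problems.} Comm. Partial Differential Equations {\bf 2} (1977), 601--614.
\bibitem{DHMP} A. Dembo, R. Huang, B. Morris and Y. Peres, {\sl Transience in growing subgraphs via evolving sets.} Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 53} (2017), 1164--1180.
\bibitem{DHS} A. Dembo, R. Huang and V. Sidoravicius, {\sl Walking within growing domains: recurrence versus transience.} Electron. J. Probab. {\bf 19} (2014), no. 106.
\bibitem{DHZ} A. Dembo, R. Huang and T. Zheng, {\sl Random walks among time increasing conductances: heat kernel estimates.} Probab. Theory Related Fields {\bf 175} (2019), 397--445.
\bibitem{Ga} J. Garnett, {\sl Positive length but zero analytic capacity.} Proc. Amer. Math. Soc. {\bf 24} (1970), 696--699.
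\bibitem{Hu} R. Huang, {\sl On random walk on growing graphs.} Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 55} (2019), 1149--1162.
\bibitem{HK} R. Huang and T. Kumagai, {\sl Stability and instability of Gaussian heat kernel estimates for random walks among time-dependent conductances.} Electron. Commun. Probab. {\bf 21} (2016), no. 5.
\bibitem{La} T.J. Laakso, {\sl Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$.} Bull. London Math. Soc. {\bf 34} (2002), 667--676.
\bibitem{LP} R. Lyons and Y. Peres, Probability on trees and networks, Cambridge University Press 2016.
\bibitem{MRV} P.J. McKenna, W. Reichel and A. Verbitsky, {\sl Mesh-independent a priori bounds for nonlinear elliptic finite difference boundary value problems.} arXiv:1404.2386 (2014).
\bibitem{PR} B. Park and S. Ray, {\sl Random walk in slowly changing environments.} Preprint (2024).
\bibitem{Va} J.L. V\'azquez, The porous medium equation: mathematical theory, Oxford University Press 2007.
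\end{thebibliography}

\end{document}
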